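\documentclass[11pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\newcommand{\dbar}{\overline\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Hearing the cohomology of a nef line bundle]
{Hearing the cohomology of a nef line bundle\\ with the $\dbar$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

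\tableofcontents

\section{Introduction}\label{intro}

The cohomology of a holomorphic vector bundle over a compact complex
manifold is the null space of the $\dbar$-Laplacian, so its dimension
can be estimated by counting small eigenvalues. Demailly's holomorphic
Morse inequalities \cite{Demailly85} are the best known outcome of this
point of view. The spectral approach matters most on manifolds that are
not projective, where one cannot argue by induction on hyperplane
sections. Here we apply it to nef line bundles.

Let $L$ be a nef line bundle and $F$ a holomorphic vector bundle over a
compact complex manifold $X$ of dimension $n$. If $X$ is projective,
then
\begin{equation}\label{question}
\dim H^q(X,F\otimes L^k)=O(k^{n-q})
\end{equation}
(see \cite{Fujita83} and \cite[Theorem 1.4.40]{Lazarsfeld04}). Demailly
\cite{Demailly12} noted that the proof breaks down when $X$ is not
algebraic, and raised the question of whether \eqref{question} remains
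true; see also \cite{WangZhou19}. For K\"ahler $X$ and $q\ge1$, the
Morse inequalities give only $o(k^n)$. Berndtsson \cite{Berndtsson02}
proved \eqref{question} on every compact complex manifold when $L$ has a
smooth metric of semipositive curvature. A nef line bundle need not have
such a metric \cite[Example 1.7]{DPS94}.

There is a parallel question for a singular metric $h$ of semipositive
curvature, with $L^k$ twisted by the multiplier ideal $\cI(h^k)$.
Matsumura \cite{Matsumura15} proved the corresponding bound on
projective manifolds and asked about the non-projective case. Wang and
Zhou \cite{WangZhou19} treated metrics with algebraic singularities, and
obtained partial answers to both questions. See also \cite{Wu20}, where
nef line bundles are studied by means of singular metrics. As far as we
know, both questions have remained open for compact K\"ahler manifolds.

We answer both for K\"ahler manifolds. The answer to Demailly's question
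is our main theorem.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold or, more generally, a compact
complex manifold bimeromorphic to one. Let $L$ be a nef line bundle on
$X$, and let $\cF$ be a coherent sheaf whose support has dimension $d$.
Then for every $q\ge0$,
\[
\dim H^q(X,\cF\otimes L^k)=O(k^{d-q})\qquad\text{as }k\to\infty.
\]
\end{theorem}

For a Hermitian metric $h$ on $L$ we write $\theta_h=i\Theta(L,h)$.
This form represents $2\pi c_1(L)$. Given a Hermitian form $\omega$ on
$X$, the bundle $L$ is \emph{nef} if for each $\eps>0$ it has a smooth
metric with $\theta_h\ge-\eps\omega$. When $\omega$ is K\"ahler, the
\emph{numerical dimension} $\nu(L)$ is the largest $j$ with
$\int_X c_1(L)^j\wedge\omega^{n-j}>0$. The exponent in
Theorem~\ref{main} cannot be lowered, as one sees by pulling back an
ample bundle to the product of a projective manifold with a torus of
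dimension $q$.

Theorem~\ref{main} rests on an eigenvalue estimate whose constant is
independent of both the line bundle and its metric. From now on
$(X,\omega)$ is a compact connected K\"ahler manifold of dimension $n$,
unless we say otherwise. Fix a Hermitian holomorphic vector bundle $E$.
Let $\cN_q(\lambda)$ be the number of eigenvalues not exceeding
$\lambda$ of the $\dbar$-Laplacian on $(n,q)$-forms with values in
$E\otimes L$.

\begin{theorem}\label{uniform}
There is a constant $C$, depending only on $(X,\omega,E)$, with the
following property. If $\lambda\ge1$ and $(L,h)$ is a holomorphic line
bundle with a smooth metric such that $\theta_h\ge-\lambda\omega$, then
\[
\cN_q(\lambda)\le C\lambda^q\int_X(\theta_h+2\lambda\omega)^{n-q}
\wedge\omega^q,\qquad 0\le q\le n.
\]
\end{theorem}

The right side depends only on $\lambda$ and $c_1(L)$. For the powers of
one semipositive metric, this is the K\"ahler case of Berndtsson's bound
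$C\lambda^q(k+\lambda)^{n-q}$. For nef $L$ it improves
\eqref{question} to $O(k^{\min(\nu(L),n-q)})$; see
Corollary~\ref{nefcor}.

Berndtsson's proof has two steps. The first shows that a
$\dbar$-closed $(n,q)$-form of low energy has only a fraction
$O(r^{2q})$ of its mass in a ball of radius $r$. This needs only a lower
bound for the curvature, and we keep it (Section~\ref{aux}). The second
uses a mean value inequality to bound the spectral kernel pointwise.
This needs an upper bound for the curvature, and the metrics that define
nefness have none that is uniform in $\eps$.

We replace the second step by a wave packet argument. It resembles the
one with which Fu
\cite[Lemma 2.1 and Section 7]{Fu05} showed that the $\dbar$-Neumann
spectrum detects finite type. (Fu and Jacobowitz \cite{FuJacobowitz}
carried that work over to powers of a line bundle with a fixed metric.)
Fu multiplies cut-off functions by holomorphic exponentials of high
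frequency. He shows that the resulting forms are almost orthogonal and
have low energy, and he compares them, by taking a trace, with a known
bound for a counting function. No pointwise estimate of an eigenform
enters.

In our setting the counterparts of the exponentials are Gaussian
sections of an auxiliary
line bundle $A$ whose curvature is close to a large multiple of $\omega$
(Section~\ref{packets}). Multiplying the eigenforms to be counted by
these sections gives the wave packets, and Berndtsson's first step makes
them almost orthogonal. The known counting function is that of a Dirac
operator twisted by $L\otimes A$. Its low spectrum is its kernel, whose
dimension is given by the index theorem however degenerate $h$ may be
(Section~\ref{twist}). The bundle $A$ is in general not holomorphic, and
this is why $X$ need not be projective. Theorems~\ref{main} and
\ref{uniform} are proved in Section~\ref{count}.

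Other ingredients also have a history. Non-holomorphic line bundles
approximating a transcendental class were used by Laeng \cite{Laeng02}.
The Gaussian sections are those of Donaldson \cite{Donaldson96}. The
spectral gap in Section~\ref{twist} is proved as in
\cite{MaMarinescu02}. The use of the index of a twisted Dirac operator
to obtain eigenvalue bounds independent of the connection goes back to
Vafa and Witten \cite{VafaWitten84}.

The same method answers Matsumura's question on K\"ahler manifolds, with
no assumption on the singularities (Section~\ref{singular}).

\begin{theorem}\label{psef}
Let $L$ be a holomorphic line bundle and $F$ a holomorphic vector bundle
over a compact K\"ahler manifold $X$ of dimension $n$. There is a
constant $C$ such that
\[
\dim H^q\big(X,F\otimes L^k\otimes\cI(h^k)\big)\le Ck^{n-q}
\]
for $0\le q\le n$, all $k\ge1$, and all singular metrics $h$ on $L$ with
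$\theta_h\ge0$ in the sense of currents.
\end{theorem}

Finally, the argument can be run backwards. This shows that one can hear
the numerical dimension (Section~\ref{hearing}).

\begin{theorem}\label{hear}
There is a constant $\lambda_0$, depending only on $(X,\omega,E)$, such
that
\[
\cN_0(\lambda)\approx\int_X(\theta_h+\lambda\omega)^n
\]
whenever $h$ is smooth, $\theta_h\ge-\omega$ and $\lambda\ge\lambda_0$.
In particular, let $L$ be nef, and give each $L^k$ any smooth metric of
curvature at least $-\omega$. Then the number $\cN_0(\lambda_0)$
attached to $L^k$ is comparable to $k^{\nu(L)}$.
\end{theorem}

The K\"ahler form is essential to the construction of $A$. We do not
settle \eqref{question} on compact complex manifolds that are not
bimeromorphic to K\"ahler ones.

The letter $C$ stands for a positive constant that may change from line
to line. Unless we say otherwise, it depends only on $(X,\omega)$ and on
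the fixed vector bundles, and not on $L$, $h$, $\lambda$ or $\mu$. The
same holds for the constants implicit in $O(\cdot)$ in
Sections~\ref{packets} and \ref{twist}, and in $\approx$.

\section{Preliminaries}\label{prelim}

We begin with the counting device. It is a variant of
\cite[Lemma 2.1]{Fu05} in which almost orthogonality is expressed by a
Bessel inequality.

\begin{lemma}\label{trace}
Let $Q$ be a non-negative, densely defined, closed form on a Hilbert
space $H$ whose operator has compact resolvent. For $t>0$, let $n_Q(t)$
be the number of eigenvalues smaller than $t$. Suppose that
$f_1,\dots,f_J\in\dom(Q)$ satisfy
\[
\sum_j|(v,f_j)|^2\le B\|v\|^2\qquad\text{for all }v\in H.
\]
Then
\[
\sum_j\|f_j\|^2\le B\,n_Q(t)+\frac1t\sum_jQ(f_j,f_j).
\]
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_{n_Q(t)}$ be orthonormal eigenvectors for the
eigenvalues smaller than $t$. By the spectral theorem,
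$\|f_j\|^2\le\sum_l|(v_l,f_j)|^2+t^{-1}Q(f_j,f_j)$. Now sum over $j$.
\end{proof}

Next we collect some identities of K\"ahler geometry; see
\cite[Chapters VI and VII]{DemaillyBook}. Let $W$ be a smooth Hermitian
vector bundle with a unitary connection $D=D'+D''$ of curvature
$\Theta$. Let $\Lambda$ be the adjoint of exterior multiplication by
$\omega$. Then
\begin{equation}\label{kahler}
[\Lambda,D']=iD''^*,\qquad[\Lambda,D'']=-iD'^*.
\end{equation}
These identities are of first order. They are checked at a point, in a
unitary frame whose connection form vanishes there, so they do not
require $D''^2=0$. Together with the Jacobi identity, they give the
Bochner--Kodaira--Nakano formula. For an $(n,q)$-form $u$ it reads
\begin{equation}\label{BKN}
(D''D''^*+D''^*D'')u=D'D'^*u+[i\Theta^{1,1},\Lambda]u .
\end{equation}
If $\vartheta$ is a real $(1,1)$-form, then
$[\vartheta,\Lambda]=\vartheta\wedge\Lambda$ on $(n,q)$-forms. The
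eigenvalues of this operator are the sums of $q$ of the $n$ eigenvalues
of $\vartheta$ with respect to $\omega$.

Now let $W=E\otimes L$ with its Chern connection. Then $D''=\dbar$, and
the left side of \eqref{BKN} is $\square u$. If
$\theta_h\ge-\lambda\omega$ with $\lambda\ge1$, then
\begin{equation}\label{curv}
[i\Theta,\Lambda]\ge-C\lambda\qquad\text{on $(n,q)$-forms.}
\end{equation}
Let $*$ be the complex linear Hodge operator. We regard $*u$ as a
section of the holomorphic bundle $\Omega_X^{n-q}\otimes E\otimes L$.
Since $D'^*=-*\dbar*$, we have $|{*u}|=|u|$ and $|\dbar{*u}|=|D'^*u|$.

For a one-form $\xi$, let $\xi^*$ be the pointwise adjoint of
$\xi\wedge\cdot\,$. Let $\eta$ be a smooth real function and $u$ a
smooth $\dbar$-closed $(n,q)$-form. From \eqref{kahler}, applied to $u$
and $\eta u$, we get
\[
\partial\eta\wedge\Lambda u=i(\dbar\eta)^*u,\qquad
\dbar\Lambda u=iD'^*u .
\]
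Applying $\dbar$ to the first equation and using the second, we find
\begin{equation}\label{ddbar}
[i\partial\dbar\eta,\Lambda]u
=\dbar\big((\dbar\eta)^*u\big)+\partial\eta\wedge D'^*u .
\end{equation}
The next lemma is an integrated form of Siu's $\partial\dbar$-Bochner
formula \cite{Siu82}, as used in \cite{Berndtsson02}.

\begin{lemma}\label{siu}
Suppose that $\theta_h\ge-\lambda\omega$ with $\lambda\ge1$. If $u$ is a
smooth $\dbar$-closed $(n,q)$-form with values in $E\otimes L$ and
$\eta\ge0$ is smooth, then
\[
\int_X\eta|\dbar{*u}|^2-([i\partial\dbar\eta,\Lambda]u,u)
\le2\Re(\square u,\eta u)+C\lambda\int_X\eta|u|^2 .
\]
\end{lemma}

\begin{proof}
Integrate by parts, first in $\square u=\dbar\dbar^*u$ and then in
\eqref{BKN}:
\begin{align*}
(\square u,\eta u)&=\int_X\eta|\dbar^*u|^2-(\dbar^*u,(\dbar\eta)^*u),\\
(\square u,\eta u)&=\int_X\eta|D'^*u|^2-(D'^*u,(\partial\eta)^*u)
+(\eta[i\Theta,\Lambda]u,u).
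\end{align*}
By \eqref{ddbar},
\[
([i\partial\dbar\eta,\Lambda]u,u)
=((\dbar\eta)^*u,\dbar^*u)+(D'^*u,(\partial\eta)^*u).
\]
Add the three equations, take real parts, and use \eqref{curv}.
\end{proof}

\section{Normal coordinates and Gaussian sections}\label{packets}

There is $r_0>0$ such that each $x\in X$ is the center of a holomorphic
chart $\{|z|<r_0\}$ which contains the geodesic ball $B(x,r_0)$ and in
which
\begin{equation}\label{normal}
\omega=i\sum_jdz_j\wedge d\bar z_j+O(|z|^2),\qquad
|z|\le\dist(x,\cdot)\le2|z|,
\end{equation}
uniformly in $x$. We also fix a smooth function
$\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and is
supported in $[0,1)$.

\begin{lemma}\label{bundle}
For each $\mu\ge1$ there is a smooth Hermitian line bundle $A=A_\mu$
with a unitary connection whose curvature satisfies
\[
i\Theta_A=\mu\omega+\beta,\qquad\sup_X|\beta|\le C .
\]
\end{lemma}

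\begin{proof}
The image of $2\pi H^2(X,\Z)$ is a lattice of full rank in $H^2(X,\R)$.
Choose a lattice point at bounded distance from the class of
$\mu\omega$, and let $\beta$ be the harmonic form representing the
difference. It is bounded because the space of harmonic forms has finite
dimension. A closed real two-form whose class lies in this lattice is
$i$ times the curvature of a unitary connection on a line bundle.
\end{proof}

The form $\beta$ need not be of type $(1,1)$.

\begin{lemma}\label{gauss}
There are constants $R$ and $\mu_0$ such that for each $\mu\ge\mu_0$ the
bundle $A_\mu$ has a finite family of smooth sections $\sigma_a$ with
the following properties.
\begin{enumerate}
\item Each $\sigma_a$ is supported in a ball of radius $2R\mu^{-1/2}$.
\item $1/3\le\sum_a|\sigma_a|^2\le C$ on $X$.
\item $\sum_a|D''\sigma_a|^2\le\mu/100$ and
$\sum_a|D'\sigma_a|^2\le C\mu$ on $X$.
\end{enumerate}
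\end{lemma}

\begin{proof}
In the chart centered at $x$, let $\mathbf e$ be a unit frame of $A$
that is parallel along the rays from the origin. Then
$D\mathbf e=\Gamma\otimes\mathbf e$, where
$\Gamma_z(v)=\int_0^1t\,(\Theta_A)_{tz}(z,v)\,dt$. By \eqref{normal} and
Lemma~\ref{bundle},
\[
\Gamma=\frac\mu2\sum_j(z_j\,d\bar z_j-\bar z_j\,dz_j)
+O(\mu|z|^3+|z|).
\]
Put $w=\sqrt\mu\,z$. For $R\ge2$ and $\mu>(R/r_0)^2$, let
\[
\sigma_x=\chi(|w|/R)\,e^{-|w|^2/2}\,\mathbf e .
\]
In $D''\sigma_x$, the derivative of the Gaussian cancels the main term
of $\Gamma^{0,1}$. Hence
\[
|D''\sigma_x|\le C\sqrt\mu\,(R^{-1}+\mu^{-1})e^{-|w|^2/4},\qquad
|D'\sigma_x|\le C\sqrt\mu\,e^{-|w|^2/4},
\]
with $C$ independent of $R$.

Let $\{x_a\}$ be a maximal $\mu^{-1/2}$-separated subset of $X$, and put
$\sigma_a=\sigma_{x_a}$. Property (1) is clear. Every $y\in X$ lies
within $\mu^{-1/2}$ of some $x_a$, and then
$|\sigma_a(y)|^2\ge e^{-1}>1/3$. Comparing volumes, we see that at most
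$C(1+t)^{2n}$ of the points $x_a$ lie within $t\mu^{-1/2}$ of $y$.
Therefore
\[
\sum_a\exp\big(-\mu\dist(x_a,y)^2/8\big)\le C .
\]
This gives (2), the second part of (3), and
$\sum_a|D''\sigma_a|^2\le C\mu(R^{-1}+\mu^{-1})^2$. It remains to choose
$R$ large and then $\m u_0$ large.
\end{proof}

\section{Twist the $\dbar$-Laplacian}\label{twist}

Fix a Hermitian holomorphic vector bundle $G$. Let $h$ be a smooth
metric on $L$ with $\theta_h\ge-\lambda\omega$, where $\lambda\ge1$.
Give
\[
W=K_X^{-1}\otimes G\otimes L\otimes A_\mu
\]
the product of the Chern connections and the connection of
Lemma~\ref{bundle}. A $W$-valued $(n,0)$-form is then a section of
$G\otimes L\otimes A_\mu$. The operator
\[
\cD=D''+D''^*
\]
on $\bigoplus_j\Lambda^{n,j}\otimes W$ is elliptic and self-adjoint. It
exchanges the forms with $j$ even and those with $j$ odd. Let $\cK$ be
its kernel on the even forms. We write $v=v_0+v'$, where $v_0$ is the
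component with $j=0$.

\begin{lemma}\label{index}
There is a constant $C_0$ such that the following hold when
$\mu\ge C_0\lambda$.
\begin{enumerate}
\item $\cD^2$ has no eigenvalue in $(0,\mu/2)$.
\item $\dim\cK\approx\int_X(\theta_h+\mu\omega)^n$.
\item If $v\in\cK$, then $\|v_0\|^2\ge\frac12\|v\|^2$ and
$\|D''v_0\|^2\le C\|v\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\vartheta=\theta_h+\mu\omega$. For smooth $v$,
\[
\|\cD v\|^2=\|D''v\|^2+\|D''^*v\|^2+2\Re(D''^2v,v).
\]
The operator $D''^2$ is exterior multiplication by $-i\beta^{0,2}$, so
it is bounded by $C$. Also
$i\Theta^{1,1}=\vartheta\otimes\mathrm{Id}+O(1)$ and
$\vartheta\ge(\mu-\lambda)\omega$. Applying \eqref{BKN} in each degree
$j\ge1$, we obtain
\begin{equation}\label{gap}
\|\cD v\|^2\ge\|D''v_0\|^2+(\mu-\lambda-C)\|v'\|^2-C\|v\|^2 .
\end{equation}
For large $C_0$ this gives (3). It also gives
$\|\cD v\|^2\ge(\mu/2)\|v\|^2$ for odd $v$. Since $\cD$ maps an even
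eigenform of $\cD^2$ with non-zero eigenvalue to an odd one with the
same eigenvalue, (1) follows.

As $\cD$ is injective on odd forms, $\dim\cK$ is the index of $\cD$ from
even to odd forms. The symbol of $\cD$ is that of the Dolbeault operator
with coefficients in the smooth bundle $G\otimes L\otimes A_\mu$. By the
index theorem \cite{AtiyahSinger68},
\[
\dim\cK=\int_X\operatorname{Td}(X)\wedge\operatorname{ch}(G)\wedge
e^{(\vartheta+\beta)/2\pi}
=\frac{\rank G}{(2\pi)^n\,n!}\int_X\vartheta^n
+\sum_{j<n}\int_X\vartheta^j\wedge\xi_j .
\]
Here $\operatorname{Td}(X)$ and $\operatorname{ch}(G)$ are represented
by fixed forms, so that $\sup_X|\xi_j|\le C$. Diagonalizing $\vartheta$
at a point and using $\vartheta\ge(\mu/2)\omega$, we see that for $j<n$,
\[
|\vartheta^j\wedge\xi_j|\le C\,\vartheta^j\wedge\omega^{n-j}
\le C\mu^{-1}\vartheta^n .
\]
This proves (2) for large $C_0$.
\end{proof}

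We now form the wave packets and count them.

\begin{proposition}\label{key}
After increasing $C_0$, the following holds. Let $\lambda\ge1$, let $h$
be smooth with $\theta_h\ge-\lambda\omega$, and let $0\le q\le n$. Let
$V$ be a finite dimensional space of sections of $G\otimes L$ of Sobolev
class $W^{1,2}$ such that
\[
\|\dbar\gamma\|^2\le\lambda\|\gamma\|^2,\qquad
\int_{B(x,r)}|\gamma|^2\le Mr^{2q}\|\gamma\|^2
\]
for all $\gamma\in V$, $x\in X$ and $r>0$. Then for every
$\mu\ge C_0\lambda$,
\[
\dim V\le CM\mu^{-q}\int_X(\theta_h+\mu\omega)^n .
\]
\end{proposition}

\begin{proof}
Take $C_0\ge\mu_0$. Let $\{\gamma_i\}$ be an orthonormal basis of $V$,
and put
\[
f_{a,i}=\gamma_i\otimes\sigma_a .
\]
These are $W$-valued $(n,0)$-forms, so $\cD f_{a,i}=D''f_{a,i}$. By
Lemma~\ref{gauss},
\[
\sum_{a,i}\|f_{a,i}\|^2\ge\frac13\dim V,\qquad
\frac2\mu\sum_{a,i}\|\cD f_{a,i}\|^2
\le\frac4\mu\Big(\frac\mu{100}+C\lambda\Big)\dim V\le\frac16\dim V,
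\]
provided that $C_0$ is large.

Next we check the Bessel inequality. Let $v$ be an even form in $L^2$.
For a fixed $a$, the Cauchy--Schwarz inequality on the support of
$\sigma_a$ gives
\[
\sum_i|(v,f_{a,i})|^2
=\sup_{\gamma\in V,\ \|\gamma\|\le1}|(v,\gamma\otimes\sigma_a)|^2
\le M(2R)^{2q}\mu^{-q}\int_X|\sigma_a|^2|v|^2 .
\]
Summing over $a$, we get
$\sum_{a,i}|(v,f_{a,i})|^2\le CM\mu^{-q}\|v\|^2$.

Apply Lemma~\ref{trace} to the form $\|\cD v\|^2$ on even forms, with
$t=\mu/2$. By Lemma~\ref{index}(1), $n_Q(t)=\dim\cK$. Hence
$\frac16\dim V\le CM\mu^{-q}\dim\cK$, and Lemma~\ref{index}(2) finishes
the proof.
\end{proof}

\section{Auxiliary estimates}\label{aux}

The following non-concentration estimate is essentially due to
Berndtsson \cite{Berndtsson02}. We prove it in a form that makes no
reference to the curvature, so that it also applies to singular metrics.

\begin{lemma}\label{spread}
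Let $1\le q\le n$ and $\lambda\ge1$. Let $V$ be a vector space of square
integrable $(n,q)$-forms with values in a bundle with a measurable
Hermitian metric. Suppose that for each $u\in V$ there is $u'\in V$ such
that $\|u'\|\le\|u\|$ and
\begin{equation}\label{weak}
-([i\partial\dbar\eta,\Lambda]u,u)
\le C_1\lambda\int_X\eta\,(|u|^2+|u'|^2)
\end{equation}
for all smooth $\eta\ge0$. Then
\[
\int_{B(x,r)}|u|^2\le C(\lambda r^2)^q\|u\|^2
\]
for all $u\in V$, $x\in X$ and $r>0$, where $C$ depends only on
$(X,\omega)$ and $C_1$.
\end{lemma}

\begin{proof}
We work in the chart centered at $x$. Put $\rho=\eps\lambda^{-1/2}$,
where $0<\eps<r_0/2$ will be chosen at the end. Until then the constants
do not depend on $\eps$. For $0<r\le2\rho$, let
\[
M(r)=\sup_{u\in V,\ \|u\|\le1}\int_{|z|<r}|u|^2,\qquad
m(r)=\sup_{r\le s\le2\rho}s^{-2q}M(s).
\]
The function $m$ is finite and non-increasing. Fix $0<r\le\rho$, write
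$t=|z|^2$, and set
\[
f(t)=\int_t^{4\rho^2}(s+r^2)^{-q}\,ds,\qquad
\eta=\chi(|z|/2\rho)f(t).
\]
We have $M(\sqrt s)\le m(r)\max(s,r^2)^q$ for $0<s\le4\rho^2$. So by
Fubini's theorem,
\begin{equation}\label{fubini}
\int_{|z|<2\rho}f(t)|v|^2
\le\int_0^{4\rho^2}(s+r^2)^{-q}M(\sqrt s)\,ds\le4\rho^2m(r)
\end{equation}
for every $v$ in the unit ball of $V$.

On $\{|z|\le\rho\}$ we compute the eigenvalues of $-i\partial\dbar\eta$
with respect to $i\sum dz_j\wedge d\bar z_j$. They are $(t+r^2)^{-q}$,
with multiplicity $n-1$, and $(t+r^2)^{-q}-qt(t+r^2)^{-q-1}$. The sum of
the $q$ smallest is $qr^2(t+r^2)^{-q-1}$. By \eqref{normal}, passing to
the metric $\omega$ changes each eigenvalue by at most
$Ct(t+r^2)^{-q}$. This error is at most $Cf(t)$, since
$f(t)\ge t(2t+r^2)^{-q}$. Thus
\[
-[i\partial\dbar\eta,\Lambda]\ge qr^2(t+r^2)^{-q-1}-Cf(t)
\qquad\text{on }\{|z|\le\rho\}.
\]
The first term on the right is positive, and it is at least
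$2^{-q-1}r^{-2q}$ on $\{|z|<r\}$. On $\{\rho\le|z|\le2\rho\}$ we have
$|\partial\dbar\eta|\le C\rho^{-2q}$. Inserting these bounds into
\eqref{weak}, and applying \eqref{fubini} to $u$ and $u'$, we obtain
\[
r^{-2q}M(r)\le C\rho^{-2q}+C\lambda\rho^2m(r),\qquad 0<r\le\rho .
\]
For $\rho\le s\le2\rho$ we have $s^{-2q}M(s)\le\rho^{-2q}$. Therefore
\[
m(r)\le C\rho^{-2q}+C\eps^2m(r).
\]
Choose $\eps$ so that the last term can be absorbed. Then
$M(r)\le C(\lambda r^2)^q$. Since $B(x,r)\subset\{|z|<r\}$, this proves
the lemma for $r\le\rho$. For $r>\rho$ it is trivial.
\end{proof}

\section{Estimates on the counting function}\label{count}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Let $Z_q$ be the space of $\dbar$-closed forms in the span of the
$(n,q)$-eigenforms with eigenvalue at most $\lambda$, and put
$Z_{n+1}=0$. Since $\dbar$ commutes with $\square$, the space $Z_q$ is
invariant under $\square$, and
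\begin{equation}\label{closed}
\cN_q(\lambda)\le\dim Z_q+\dim Z_{q+1}.
\end{equation}

Let $u\in Z_q$. Lemma~\ref{siu} with $\eta=1$ gives
$\|\dbar{*u}\|^2\le C\lambda\|{*u}\|^2$. For general $\eta$ it gives
\eqref{weak} with $u'=\square u/\lambda$. Hence
\[
\int_{B(x,r)}|{*u}|^2\le C\lambda^qr^{2q}\|{*u}\|^2 ,
\]
by Lemma~\ref{spread} if $q\ge1$, and trivially if $q=0$. Apply
Proposition~\ref{key} to $V=*Z_q$ and $G=\Omega_X^{n-q}\otimes E$, with
$C\lambda$ in place of $\lambda$. We obtain a constant $C_2\ge1$ such
that
\begin{equation}\label{allmu}
\dim Z_q\le C\Big(\frac\lambda\mu\Big)^q\int_X(\theta_h+\mu\omega)^n
\qquad\text{for all }\mu\ge C_2\lambda .
\end{equation}

It remains to choose $\mu$. The form $\tau=\theta_h+2\lambda\omega$ is
K\"ahler, and $\tau\ge\lambda\omega$. Put
\[
s_j=\int_X\tau^j\wedge\omega^{n-j},\qquad t_j=s_j/s_{j-1}.
\]
The Khovanskii--Teissier inequalities for K\"ahler classes
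\cite[Section 5]{Demailly93} state that $s_j^2\ge s_{j-1}s_{j+1}$.
Therefore $t_1\ge\dots\ge t_n\ge\lambda$. Let $p=n-q$ and
$t=t_{\max(p,1)}$. Then $s_j\le s_p\,t^{j-p}$ for $0\le j\le n$. With
$\mu=C_2t$ we have
\[
\int_X(\theta_h+\mu\omega)^n\le\sum_j\binom nj s_j\mu^{n-j}
\le(1+C_2)^n\,s_p\,t^q .
\]
So \eqref{allmu} gives $\dim Z_q\le C\lambda^qs_{n-q}$. For $q<n$ we
have $\lambda^{q+1}s_{n-q-1}\le\lambda^qs_{n-q}$, and the theorem
follows from \eqref{closed}.
\end{proof}

\begin{corollary}\label{nefcor}
For each holomorphic vector bundle $F$ on $X$ there is a constant $C$
such that
\[
\dim H^q(X,F\otimes L)\le C\int_X(c_1(L)+\omega)^{n-q}\wedge\omega^q
\]
for $0\le q\le n$ and all nef line bundles $L$. In particular, for a
fixed nef $L$,
\[
\dim H^q(X,F\otimes L^k)=O\big(k^{\min(\nu(L),\,n-q)}\big).
\]
\end{corollary}

\begin{proof}
Take $E=K_X^{-1}\otimes F$ and a metric on $L$ with
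$\theta_h\ge-\omega$. By Hodge theory the dimension is at most
$\cN_q(1)$. Apply Theorem~\ref{uniform}, and note that the numbers
$\int_Xc_1(L)^j\wedge\omega^{n-j}$ are non-negative. For the last
assertion, replace $L$ by the nef line bundle $L^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In this proof $X$ is as in the statement of the theorem. Write
$h^q_k(\cF)=\dim H^q(X,\cF\otimes L^k)$. We use induction on $d$, the
case $d=0$ being clear.

The sheaf $\cF$ is annihilated by a product of powers of the ideal
sheaves of the irreducible components of its support. It therefore has a
finite filtration whose quotients are coherent sheaves on these reduced
components. Since $h^q_k$ is subadditive in short exact sequences, we
may assume that $\cF$ is a coherent sheaf on a reduced irreducible
subvariety $S$ of dimension $d$, with support $S$.

There is a modification $\pi\colon Y\to S$ such that $Y$ is a compact
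K\"ahler manifold and $\cG=\pi^*\cF/\text{torsion}$ is locally free.
Indeed, $S$ is bimeromorphic to a compact K\"ahler manifold $Y_0$
\cite{Fujiki78, Varouchas89}, and $\cF$ becomes locally free modulo
torsion on some modification of $S$ \cite{Rossi68}. By Hironaka's
theorems \cite{Hironaka75}, this modification is dominated by a sequence
of blow-ups of $Y_0$ with smooth centers, and such a blow-up is
K\"ahler. The bundle $\pi^*L$ is nef, so Corollary~\ref{nefcor} gives
\[
\dim H^q(Y,\cG\otimes\pi^*L^k)=O(k^{d-q}).
\]

For $j\ge1$, the coherent sheaf $R^j\pi_*\cG$ is supported in the set of
points whose fiber has dimension at least $j$. The preimage of this set
is a proper subvariety of $Y$, so the set has dimension at most $d-j-1$.
The Leray spectral sequence and the induction hypothesis now give
\[
h^q_k(\pi_*\cG)\le\dim H^q(Y,\cG\otimes\pi^*L^k)
+\sum_{j\ge1}h^{q-j-1}_k(R^j\pi_*\cG)=O(k^{d-q}).
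\]
Finally, the natural map $\phi\colon\cF\to\pi_*\cG$ is an isomorphism
outside a proper subvariety of $S$. Using the induction hypothesis once
more, we conclude that
\[
h^q_k(\cF)\le h^q_k(\ker\phi)+h^{q-1}_k(\operatorname{coker}\phi)
+h^q_k(\pi_*\cG)=O(k^{d-q}).\qedhere
\]
\end{proof}

\section{Singular metrics}\label{singular}

This section contains the proof of Theorem~\ref{psef}. The passage
through complete K\"ahler metrics follows \cite{DPS01, Fujino12}. Put
$E=K_X^{-1}\otimes F$. Fix a smooth metric $h_0$ on $L$ and a number
$b\ge1$ with $-b\omega\le\theta_{h_0}\le b\omega$. Constants may now
depend on $b$, but not on $h$ or $k$.

Fix $k$. By the equisingular approximation theorem
\cite[Theorem 2.3]{DPS01}, there is a metric $g=h_0^ke^{-\varphi}$ on
$L^k$ such that $\varphi$ is quasi-plurisubharmonic and smooth outside a
proper analytic set $Z$, and
\[
\theta_g\ge-\omega,\qquad\cI(g)=\cI(h^k).
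\]
Let $Y=X\setminus Z$. Choose a quasi-plurisubharmonic function
$\psi<-e$ on $X$ that is smooth on $Y$ and tends to $-\infty$ along $Z$.
For a large number $T$, the form
\[
\widetilde\omega=T\omega+i\partial\dbar\big(1/\log(-\psi)\big)
\]
dominates $\omega+i\partial\Psi\wedge\dbar\Psi$ on $Y$, where
$\Psi=\log\log(-\psi)$. It is therefore a complete K\"ahler form on $Y$.
It has a bounded potential near each point of $X$.

For $0\le\delta\le1$, put $\omega_\delta=\omega+\delta\widetilde\omega$.
Let $L^2_\delta$ be the space of $(n,q)$-forms on $Y$ with values in
$E\otimes L^k$ that are square integrable for $\omega_\delta$ and $g$.
For such a form, the density $|u|^2_\delta\,dV_\delta$ is non-increasing
in $\delta$, and it is independent of $\delta$ when $q=0$
\cite[VIII.6.3]{DemaillyBook}.

Consider the sheaves on $X$ of forms $u$ for which $u$ and $\dbar u$ are
locally in $L^2_\delta$. They are fine, and they form a resolution of
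$F\otimes L^k\otimes\cI(g)$. Indeed, on $U\setminus Z$, with $U$ a small
ball, a large multiple of the bounded potential of $\omega_\delta$
serves as a weight in the $L^2$ existence theorem
\cite[VIII.6.1]{DemaillyBook}. In degree zero, square integrable
holomorphic forms extend across $Z$. Thus the cohomology of the complex
$(L^2_\delta,\dbar)$ is
\[
H=H^q\big(X,F\otimes L^k\otimes\cI(h^k)\big),
\]
compatibly with the inclusions between the spaces $L^2_\delta$. Since
$H$ has finite dimension, $\dbar$ has closed range. Each class thus has
a unique representative of least norm in $L^2_\delta$. Let $V$ be the
vector space of these representatives for $\delta=0$. Then
$\dim V=\dim H$.

\begin{lemma}\label{limit}
Every $u\in V$ satisfies, with norms taken for $\omega$ and $g$ on $Y$,
\begin{equation}\label{two}
\|\dbar{*u}\|^2\le C\|u\|^2,\qquad
-([i\partial\dbar\eta,\Lambda]u,u)\le C\int_Y\eta|u|^2
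\end{equation}
for all non-negative $\eta\in C^\infty(X)$.
\end{lemma}

\begin{proof}
For $\delta>0$, let $u_\delta$ be the representative of least norm in
$L^2_\delta$ of the class of $u$. We first show that
\begin{equation}\label{strong}
\|u-u_\delta\|_\delta\to0\qquad\text{as }\delta\to0 .
\end{equation}
Since $u_\delta$ is orthogonal to $u-u_\delta$, we have
$\|u-u_\delta\|_\delta^2\le\|u\|_0^2-\|u_\delta\|_\delta^2$. So it is
enough to show that $\ell=\liminf\|u_\delta\|_\delta$ is at least
$\|u\|_0$. Choose a sequence $\delta_j\to0$ that realizes $\ell$ and
along which $u_{\delta_j}$ converges weakly in $L^2_1$, say to
$\tilde u$. For each $\delta>0$ the sequence is eventually bounded in
$L^2_\delta$, so it converges weakly there too, and
$\|\tilde u\|_\delta\le\ell$. By monotone convergence,
$\|\tilde u\|_0\le\ell$. The class of $u$ is a closed affine subspace of
$L^2_1$, so it contains $\tilde u$. Hence
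$\|u\|_0\le\|\tilde u\|_0\le\ell$, which proves \eqref{strong}.

Next we prove \eqref{two} for $v=u_\delta$ and the metric
$\omega_\delta$. The form $v$ satisfies $\dbar v=0$ and $\dbar^*v=0$, so
it is smooth on $Y$. Since $\omega_\delta\ge\omega$, we have
$[i\Theta,\Lambda]\ge-C$, and $d\eta$ and $\partial\dbar\eta$ are
bounded, all uniformly in $\delta$. By completeness there are smooth
functions $0\le\chi_j\le1$ with compact support in $Y$ such that
$\chi_j\to1$ and $\sup|d\chi_j|\to0$. Pairing \eqref{BKN} with
$\chi_j^2v$ gives
\[
\|\chi_jD'^*v\|^2\le2\sup|d\chi_j|\,\|\chi_jD'^*v\|\,\|v\|+C\|v\|^2 .
\]
Hence $\|D'^*v\|^2\le C\|v\|^2$, which is the first inequality. Now pair
\eqref{BKN} with $\chi_j\eta v$ and \eqref{ddbar} with $\chi_jv$. The
terms that contain $d\chi_j$ tend to zero, and we obtain
\[
([i\partial\dbar\eta,\Lambda]v,v)=\Re(D'^*v,(\partial\eta)^*v)
\ge-C\int_Y\eta|v|^2 .
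\]
This is the second inequality.

Finally, let $\delta\to0$. By \eqref{strong}, we may replace $u_\delta$
by $u$ in the second inequality at the cost of an error that tends to
zero. Dominated convergence then gives that inequality for $\omega$.
Also by \eqref{strong}, $*_\delta u_\delta\to*u$ in $L^2$ on compact
subsets of $Y$. The first inequality follows by weak lower
semicontinuity on these subsets.
\end{proof}

We can now finish the proof of Theorem~\ref{psef}. Let $\gamma=*u$ with
$u\in V$. By Lemma~\ref{limit}, and by Lemma~\ref{spread} with
$\lambda=1$ and $u'=0$,
\begin{equation}\label{gbounds}
\|\dbar\gamma\|_g^2\le C\|\gamma\|_g^2,\qquad
\int_{B(x,r)}|\gamma|_g^2\le Cr^{2q}\|\gamma\|_g^2 .
\end{equation}
(For $q=0$ the second bound is trivial.) Since $\varphi$ is bounded
above, $\gamma$ and $\dbar\gamma$ are also square integrable for the
smooth metric $h_0^k$. The formula for $\dbar\gamma$ on $Y$ then holds
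across $Z$ \cite[VIII.7.3]{DemaillyBook}. As $\dbar$ is elliptic on
sections, $\gamma$ is of class $W^{1,2}$ on $X$.

We have $i\partial\dbar\varphi\ge-(bk+1)\omega$. By
\cite[Theorem 1]{BlockiKolodziej07}, there are smooth functions
$\varphi_j$ that decrease to $\varphi$ and satisfy the same inequality.
The smooth metrics $g_j=h_0^ke^{-\varphi_j}$ increase to $g$, and
$\theta_{g_j}\ge-3bk\,\omega$. Since $V$ has finite dimension, there is
$j$ such that $\|\gamma\|_g^2\le2\|\gamma\|_{g_j}^2$ for all
$\gamma\in*V$. So \eqref{gbounds} holds for $g_j$, with $2C$ in place of
$C$. Apply Proposition~\ref{key} to $(L^k,g_j)$ and the space $*V$, with
$\lambda=Ck$, $M=C$ and $\mu=C_0\lambda$. The form $\theta_{g_j}$ is
cohomologous to $k\theta_{h_0}$, so
\[
\dim H\le C\mu^{-q}\int_X(k\theta_{h_0}+\mu\omega)^n\le Ck^{n-q}.
\]
This proves Theorem~\ref{psef}.

\section{Hearing the numerical dimension}\label{hearing}

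It remains to prove Theorem~\ref{hear}. Let $\theta_h\ge-\omega$. For
$\lambda\ge2$ we have
$\theta_h+2\lambda\omega\le3(\theta_h+\lambda\omega)$, so the upper
bound follows from Theorem~\ref{uniform}.

For the lower bound we exchange the roles of the two operators. Apply
Section~\ref{twist} with $G=K_X\otimes E$, with $1$ in place of
$\lambda$, and with $\mu\ge\max(C_0,2)$. Let $\{v_l\}$ be an orthonormal
basis of $\cK$. Contract the component $(v_l)_0$ with $\sigma_a$, using
the metric of $A$. This gives sections
\[
f_{a,l}=\langle(v_l)_0,\sigma_a\rangle_A
\]
of $K_X\otimes E\otimes L$. Since the connection on $A$ is unitary,
\[
|\dbar f_{a,l}|\le|D''(v_l)_0|\,|\sigma_a|+|(v_l)_0|\,|D'\sigma_a| .
\]
Lemmas~\ref{gauss} and \ref{index}(3) therefore give, for some constant
$C_3\ge1$,
\[
\sum_{a,l}\|f_{a,l}\|^2\ge\frac16\dim\cK,\qquad
\sum_{a,l}\|\dbar f_{a,l}\|^2\le C_3\mu\dim\cK .
\]
For every square integrable section $s$ of $K_X\otimes E\otimes L$,
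\[
\sum_{a,l}|(s,f_{a,l})|^2=\sum_a\sum_l|(s\otimes\sigma_a,v_l)|^2
\le\sum_a\|s\otimes\sigma_a\|^2\le C\|s\|^2 .
\]
Apply Lemma~\ref{trace} to the form $\|\dbar s\|^2$ with $t=12C_3\mu$.
Together with Lemma~\ref{index}(2), it yields
\[
\int_X(\theta_h+\mu\omega)^n\le C\dim\cK\le C\,\cN_0(12C_3\mu).
\]
Given $\lambda\ge\lambda_0=12C_3\max(C_0,2)$, take
$\mu=\lambda/(12C_3)$. Then
$\theta_h+\lambda\omega\le24C_3(\theta_h+\mu\omega)$, and the lower
bound follows.

If $L$ is nef, the integral attached to $L^k$ is
$\int_X(2\pi k\,c_1(L)+\lambda_0\omega)^n$. This is a polynomial in $k$
of degree $\nu(L)$ with non-negative coefficients, which gives the last
assertion of Theorem~\ref{hear}.

\begin{thebibliography}{DPS01}

\bibitem[AS68]{AtiyahSinger68}
M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators.
III}, Ann. of Math. \textbf{87} (1968), 546--604.

\bibitem[Be02]{Berndtsson02}
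B.~Berndtsson, \emph{An eigenvalue estimate for the $\dbar$-Laplacian},
J. Differential Geom. \textbf{60} (2002), 295--313.

\bibitem[BK07]{BlockiKolodziej07}
Z.~B{\l}ocki and S.~Ko{\l}odziej, \emph{On regularization of
plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc.
\textbf{135} (2007), 2089--2093.

\bibitem[De85]{Demailly85}
J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse
pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985),
189--229.

\bibitem[De93]{Demailly93}
J.-P. Demailly, \emph{A numerical criterion for very ample line
bundles}, J. Differential Geom. \textbf{37} (1993), 323--374.

\bibitem[De12]{Demailly12}
J.-P. Demailly, \emph{Analytic methods in algebraic geometry},
International Press, 2012.

\bibitem[De]{DemaillyBook}
J.-P. Demailly, \emph{Complex analytic and differential geometry},
online book, Institut Fourier.

\bibitem[DPS94]{DPS94}
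J.-P. Demailly, T.~Peternell and M.~Schneider, \emph{Compact complex
manifolds with numerically effective tangent bundles}, J. Algebraic
Geom. \textbf{3} (1994), 295--345.

\bibitem[DPS01]{DPS01}
J.-P. Demailly, T.~Peternell and M.~Schneider, \emph{Pseudo-effective
line bundles on compact K\"ahler manifolds}, Internat. J. Math.
\textbf{12} (2001), 689--741.

\bibitem[Do96]{Donaldson96}
S.~K. Donaldson, \emph{Symplectic submanifolds and almost-complex
geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem[Fu05]{Fu05}
S.~Fu, \emph{Hearing the type of a domain in $\mathbb C^2$ with the
$\dbar$-Neumann Laplacian}, arXiv:math/0508475.

\bibitem[FJ07]{FuJacobowitz}
S.~Fu and H.~Jacobowitz, \emph{The $\dbar$-cohomology groups,
holomorphic Morse inequalities, and finite type conditions},
arXiv:0712.1218.

\bibitem[Fk78]{Fujiki78}
A.~Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler
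spaces}, Publ. Res. Inst. Math. Sci. \textbf{14} (1978), 1--52.

\bibitem[Fn12]{Fujino12}
O.~Fujino, \emph{A transcendental approach to Koll\'ar's injectivity
theorem}, Osaka J. Math. \textbf{49} (2012), 833--852.

\bibitem[Ft83]{Fujita83}
T.~Fujita, \emph{Vanishing theorems for semipositive line bundles},
Lecture Notes in Math., vol. 1016, Springer, 1983, 519--528.

\bibitem[Hi75]{Hironaka75}
H.~Hironaka, \emph{Flattening theorem in complex-analytic geometry},
Amer. J. Math. \textbf{97} (1975), 503--547.

\bibitem[La02]{Laeng02}
L.~Laeng, \emph{Estimations spectrales asymptotiques en g\'eom\'etrie
hermitienne}, thesis, Universit\'e de Grenoble I, 2002.

\bibitem[Lz04]{Lazarsfeld04}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry. I}, Springer,
2004.

\bibitem[MM02]{MaMarinescu02}
X.~Ma and G.~Marinescu, \emph{The spin$^c$ Dirac operator on high tensor
powers of a line bundle}, Math. Z. \textbf{240} (2002), 651--664.

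\bibitem[Ma15]{Matsumura15}
S.~Matsumura, \emph{A Nadel vanishing theorem for metrics with minimal
singularities on big line bundles}, Adv. Math. \textbf{280} (2015),
188--207.

\bibitem[Ro68]{Rossi68}
H.~Rossi, \emph{Picard variety of an isolated singular point}, Rice
Univ. Studies \textbf{54} (1968), 63--73.

\bibitem[Si82]{Siu82}
Y.-T. Siu, \emph{Complex-analyticity of harmonic maps, vanishing and
Lefschetz theorems}, J. Differential Geom. \textbf{17} (1982), 55--138.

\bibitem[VW84]{VafaWitten84}
C.~Vafa and E.~Witten, \emph{Eigenvalue inequalities for fermions in
gauge theories}, Comm. Math. Phys. \textbf{95} (1984), 257--276.

\bibitem[Va89]{Varouchas89}
J.~Varouchas, \emph{K\"ahler spaces and proper open morphisms}, Math.
Ann. \textbf{283} (1989), 13--52.

\bibitem[WZ19]{WangZhou19}
Z.~Wang and X.~Zhou, \emph{Asymptotic estimate of cohomology groups
valued in pseudo-effective line bundles}, preprint, 2019.

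\bibitem[Wu20]{Wu20}
J.~Wu, \emph{An eigenvalue estimate for the $\dbar$-Laplacian associated
to a nef line bundle}, preprint, 2020.

\end{thebibliography}

\end{document}
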